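# Exponential mixing and statistical stability for generic partially hyperbolic surface endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $2\le r\le\infty$, an open and dense set of $C^r$ partially hyperbolic local diffeomorphisms of the 2-torus has the following properties. There are finitely many physical measures, and their basins cover almost every point. Each is exponentially mixing up to a period, and each depends Hölder continuously on the map. No assumption is made on the sign or size of the central Lyapunov exponent. In an open and dense set of finite-parameter families, finiteness and exponential mixing hold at *every* parameter.

## 1. Introduction

Let $M=\mathbb R^2/\mathbb Z^2$. A local diffeomorphism $F$ of $M$ is *partially hyperbolic* if $DF$ maps a continuous field $\mathcal C$ of closed cones strictly into itself and expands its vectors uniformly exponentially. Let $\mathcal{PH}^r$ be the space of such maps of class $C^r$. Each has a continuous invariant central line field $E^c$. The unstable direction $E^u(\hat z)$ depends on the choice of a *past* $\hat z=(z_0,z_{-1},\dots)$, where $F(z_{-j-1})=z_{-j}$.

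Put $e_n(z)=\frac1n\sum_{j<n}\delta_{F^jz}$. An invariant probability $\mu$ is *physical* if its basin $B(\mu)=\{z:e_n(z)\to\mu\}$ has positive area. It is *$u$-Gibbs* if its lift $\hat\mu$ to the space of pasts has absolutely continuous conditional measures on unstable curves. Let $\mathcal G(F)$ be the set of $u$-Gibbs measures. The Lyapunov exponents are denoted $\chi^c<\chi^u$.

An ergodic $\mu$ is *exponentially mixing up to a period* if $\mu=\frac1p\sum_{l\in\mathbb Z/p}\mu^{(l)}$, with mutually singular probabilities satisfying $F_*\mu^{(l)}=\mu^{(l+1)}$, and
$$\Big|\int\varphi\cdot\psi\circ F^n\,d\mu-\frac1p\sum_l\mu^{(l)}(\varphi)\,\mu^{(l+n)}(\psi)\Big|\le Ce^{-cn}\|\varphi\|_{C^1}\|\psi\|_{C^1}.\tag{1}$$

### Previous results

Tsujii [T1] proved that a *residual* set of maps in $\mathcal{PH}^r$, $r\ge2$, has finitely many physical measures whose basins cover almost every point. For $r\ge19$ he allowed critical points, and he also treated almost every parameter of typical sufficiently smooth families. In [T1, §2] he proposed that there should be an *open and dense* set of such maps on which the physical measures are hyperbolic and vary continuously.

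Rates of mixing and stability have been known under additional hypotheses of two kinds.

* **A definite sign of the central exponent.** This is the theory of mostly contracting or mostly expanding systems; see for instance [BV, ABV, D1, ALP, An].
* **Transversality strong enough to beat the worst central contraction.** This covers perturbations of circle extensions [Z], the strongly pinched maps of Castorrini and Liverani [CL], and virtually expanding maps [T2, CF]. For diffeomorphisms there is a perturbative result near time-one maps of Anosov flows [P].

Using a hypothesis of the second kind, Tsujii and Zhang [TZ] constructed an open set on which the physical measure varies smoothly while $\chi^c$ changes sign. Thus zero exponents are unavoidable in generic families. They suggested that statistical bifurcations of partially hyperbolic systems may be much milder than those of Hénon maps.

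Cantarino and Santiago [CS] proved absolute continuity of fully supported ergodic $u$-Gibbs measures with $\chi^c>0$, for strongly transitive maps whose unstable direction depends on the past.

### New results

**Main Theorem.** *For $2\le r\le\infty$ there is an open and dense subset of $\mathcal{PH}^r$ on which:*

1. *there are finitely many physical measures, and their basins cover Lebesgue almost every point;*
2. *each physical measure is exponentially mixing up to a period;*
3. *the number of physical measures is locally constant, and each is a locally Hölder function of the map.*

This follows from three more precise theorems. Call $\mu$ *special* if $E^u(\hat z)$ is $\hat\mu$-almost surely a function of $z_0$. Call $F$ *nondegenerate* if no ergodic $u$-Gibbs measure with $\chi^c\ge0$ is special.

**Theorem A.** *A nondegenerate $F\in\mathcal{PH}^2$ has finitely many ergodic $u$-Gibbs measures, and they are exactly its physical measures. Their basins contain almost every point of every $C^2$ curve tangent to $\mathcal C$. Those with $\chi^c\ge0$ are absolutely continuous. All of them are exponentially mixing up to a period.*

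The maps $(x,y)\mapsto(2x,y+\alpha)$ show that the hypothesis cannot be omitted.

**Theorem B.** *There is an open set $\mathcal T\subset\mathcal{PH}^2$ of nondegenerate maps with the following property. For all $d\ge0$ and $2\le r\le\infty$, the families contained entirely in $\mathcal T$ are open and dense among $C^r$ families $(F_s)_{s\in[0,1]^d}$ in $\mathcal{PH}^r$.*

**Theorem C.** *Let $s\mapsto F_s$ be a continuous map from a metric space to the nondegenerate maps in $\mathcal{PH}^2$. Suppose that $s\mapsto\mathcal G(F_s)$ is Hausdorff continuous at $s_0$; this is automatic if $F_{s_0}$ has a unique physical measure. Then near $s_0$ the number of physical measures is constant, and they can be labelled so that, for some $\alpha>0$,*
$$|\mu_i(F_s)(\varphi)-\mu_i(F_{s'})(\varphi)|\le C\|\varphi\|_{C^1}\,d_{C^1}(F_s,F_{s'})^\alpha .$$
*If $\chi^c(\mu_i(F_{s_0}))\ge0$, these measures have densities, which are Hölder in $L^1$ as functions of the map. If $\mu_i(F_{s_0})$ is mixing, then (1) holds near $s_0$ with $p=1$ and uniform constants.*

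*Proof of the Main Theorem.* By Theorem B with $d=0$, the set $\mathcal T\cap\mathcal{PH}^r$ is open and dense. On this Baire space the upper semicontinuous map $\mathcal G$ has a dense set of continuity points. Take the union of the neighbourhoods given by Theorem C, and apply Theorem A. ∎

For local diffeomorphisms, this settles the openness and continuity parts of Tsujii's proposal. It also shows that in generic families a change of sign of $\chi^c$ destroys neither finiteness nor exponential mixing. I do not prove that physical measures are generically hyperbolic or differentiable in the map, and I do not treat critical points.

### Method

A theorem from geometric measure theory shows that a singular ergodic $u$-Gibbs measure determines both the slope and the curvature of its unstable curves (§3). For $\chi^c\ge0$ this requires more coincidences than a generic family can have (§8).

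Non-speciality gives a Sobolev contraction, but only along typical orbit segments (§4). To use it, we interpolate between $H^1$ and a space in which atypical segments have exponentially small norm (§6). This is what removes the pinching assumptions.

## 2. Preliminaries

Put $\phi^c=\log|DF|_{E^c}|$ and $\phi^u=\log|\det DF|-\phi^c$, so that $\chi^{c}(\mu)=\mu(\phi^{c})$ and $\chi^{u}(\mu)=\mu(\phi^{u})$. Write $S_n$ for Birkhoff sums. There is $\sigma>0$ such that
$$S_n\phi^u\ge\sigma n-C,\qquad S_n(\phi^u-\phi^c)\ge\sigma n-C,$$
$$\|DF^n\|\asymp|DF^nv|\asymp e^{S_n\phi^u},\qquad\|(DF^n)^{-1}\|\asymp e^{-S_n\phi^c},\tag{2}$$
for unit vectors $v$ whose angle with $E^c$ is bounded below. A direction at angle $\theta$ from $E^c$ enters $\mathcal C$ within $C(1+|\log\theta|)$ steps. The constants are locally uniform in $F$, and $E^c,\phi^c,\phi^u$ are continuous in $(F,z)$.

An *admissible curve* is tangent to $\mathcal C$, has length in $[\delta,2\delta]$, and has $K$-Lipschitz unit tangent. A *standard pair* is a probability on an admissible curve whose density has $K'$-Lipschitz logarithm [D2]. Let $\mathcal A$ be the closed convex hull of the standard pairs.

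Fix $\delta$ small and $K,K'$ large. For all large $n$ and all $G$ near $F$, every standard pair can be cut into arcs, called *$n$-pieces*, whose normalized $G^n$-images are standard pairs. In particular $G^n_*\mathcal A\subset\mathcal A$. The $j$-th image of an $n$-piece has length at most $Ce^{-\sigma(n-j)}$.

Each past has a local unstable curve $\gamma(\hat z)$ centred at $z_0$. It is admissible, and depends continuously on $(F,\hat z)$ in the $C^2$ topology. We regard all spaces of pasts as subsets of $M^{\mathbb N}$.

We use the following standard facts [BDV, Ch. 11; BV; LY; QXZ]. Results stated for diffeomorphisms apply because the space of pasts is a partially hyperbolic attractor of $(z,w)\mapsto(Fz,\iota(z)+\epsilon w)$, where $\iota$ embeds $M$ in $\mathbb R^4$.

**(F1)** The set $\mathcal G(F)\subset\mathcal A$ is nonempty, compact and convex, and is upper semicontinuous in $F\in\mathcal{PH}^2$. It contains almost all ergodic components of its elements, and all limits of $\frac1n\sum_{j<n}F^j_*\nu_n$ with $\nu_n\in\mathcal A$.

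**(F2)** If $\mu\in\mathcal G(F)$, its entropy $h(\mu)$ is at least $\chi^u(\mu)$. A Borel set is $\mu$-null if and only if it meets $\hat\mu$-almost every $\gamma(\hat z)$ in zero length.

**(F3)** For $a>0$ let $\Lambda_a=\{z:S_n\phi^c(z)\le-an\text{ for all }n\ge1\}$. An ergodic measure with $\chi^c<-2a$ gives $\Lambda_a$ mass at least $c(a)>0$. Points of $\Lambda_a$ have stable curves of uniform size, tangent to $E^c$. Holonomy along them between admissible curves is absolutely continuous, with Jacobian bounded above and below. All constants are locally uniform in $F$.

**Lemma 1.** *If $\mathcal K$ is a compact set of probabilities disjoint from $\mathcal G(F)$, then $\nu\{e_n\in\mathcal K\}\le Ce^{-cn}$ for all standard pairs $\nu$. Consequently, for almost every point of an admissible curve, all limits of $e_n(z)$ are $u$-Gibbs.*

*Proof.* By separation and compactness it suffices to bound $\nu\{S_n\psi\ge0\}$, where $\psi$ is continuous and has negative integral for every measure in $\mathcal G(F)$.

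By (F1) there is $a>0$ with $\nu(S_T\psi)\le-2aT$ for all $\nu\in\mathcal A$ and all large $T$. The oscillation of $S_T\psi$ on a $T$-piece is $o(T)$. So for a fixed large $T$ the pieces $A$ satisfy $\sum_A\nu(A)\max_AS_T\psi\le-aT$. For small $t>0$ this gives
$$\sum_A\nu(A)\exp(t\max_AS_T\psi)\le e^{-taT/2}.$$
Iterate, and apply Markov's inequality and the Borel–Cantelli lemma. ∎

**Lemma 2.** *A compact invariant set of pasts whose projection meets $B(\mu)$ contains $\operatorname{supp}\hat\mu$.*

*Proof.* The empirical measures of a past over a point of $B(\mu)$ converge to the unique invariant lift $\hat\mu$. ∎

## 3. Folding entropy of jets

For $k=0,1,2$ let $J^k$ be the space of $k$-jets of curves in $M$. These record a point, then a tangent line, then a curvature. The map $F$ induces a covering $F_k$ of $J^k$, and the preimages of a jet correspond bijectively to the preimages of its base point.

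Let $j^k(\hat z)$ be the $k$-jet of $\gamma(\hat z)$ at $z_0$. Put $\mu^k=j^k_*\hat\mu$, an $F_k$-invariant measure. Define the conditional entropies
$$h_k(\mu)=H_{\hat\mu}(z_{-1}\mid j^k).$$
Then $h_2\le h_1\le h_0$, and $h_0$ is Ruelle's folding entropy.

**Lemma 3.** *The function $h_k$ is upper semicontinuous in $(F,\mu)$, and is affine on finite convex combinations of ergodic measures. If $\mu$ is an ergodic $u$-Gibbs measure, then:*

1. *$\chi^u+\min(\chi^c,0)\le h_0\le\chi^u+\max(\chi^c,0)$.*
2. *Almost surely, the conditional probability of $z_{-n}$ given $j^k$ is $e^{-nh_k+o(n)}$.*
3. *$\mu$ is special if and only if $h_1=h_0$.*
4. *For $k\le1$ and $\varepsilon>0$ there is a continuous $g_k>0$ on $J^k$, with sum $1$ on every fibre of $F_k$, such that $-\int\log g_k\,d\mu^k<h_k+\varepsilon$.*

*Proof.* Take a finite partition $\mathcal P$ of $M$ with $\mu$-null boundary, such that $F$ and nearby maps are injective on its atoms. Then
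$$h_k=\inf_{\mathcal Q}H\big(\mathcal P(z_{-1})\mid\mathcal Q(j^k)\big),$$
where $\mathcal Q$ runs over finite partitions of $J^k$ with $\mu^k$-null boundary. The joint law of $(z_{-1},j^k)$ is continuous in $(F,\mu)$, which proves semicontinuity. Affinity holds because $z_0$ determines the ergodic component.

(1) We have $h_0\le h(\mu)\le\chi^u+\max(\chi^c,0)$ by Ruelle's inequality. The lower bound follows from (F2) and the folding inequality $h(\mu)\le h_0-\min(\chi^c,0)$ of [L].

(2) Let $g(j)$ be the $\mu^k$-conditional probability of $j$ given $F_kj$. The probability in question is the product of $g$ along the last $n$ jets of the past, and $-\int\log g\,d\mu^k=h_k$. Apply Birkhoff's theorem.

(3) The same product formula gives $H(z_{-n}\mid j^k)=nh_k$. If $h_1=h_0$, then $j^1$ is conditionally independent of $z_{-n}$ given $z_0$, for every $n$. Hence it is conditionally independent of the whole past, which determines it. So it is a function of $z_0$. The converse is immediate.

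(4) Extend $g$ to a Borel function with all fibre sums equal to $1$. Replace it by $(1-t)g+t/D$, where $D$ is the number of preimages and $t$ is small. Approximate this function by continuous functions with the same positive bounds, and renormalize on fibres. ∎

We need a result from geometric measure theory. Let $\mathbb G$ be either $\mathbb R^2$ with the frame $(X,Y)=(\partial_x,\partial_y)$, or the Heisenberg group $\mathbb R^3$ with the frame $(X,Y)=(\partial_x+p\,\partial_y,\partial_p)$. A $C^1$ curve with tangent $X+qY$ is *horizontal with slope $q$*.

**Theorem** ([DR] for the plane, [DMMPR] in general). *Let $I_1,I_2$ be disjoint compact intervals. For $i=1,2$, let $\nu_i$ be a finite measure on $\mathbb G$ which is an integral of absolutely continuous measures on horizontal curves with slopes in $I_i$. Then $\nu_1\wedge\nu_2$ is absolutely continuous with respect to Lebesgue measure on $\mathbb G$.*

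In the terminology of [DMMPR], the decomposability bundle of $\nu_1\wedge\nu_2$ contains two independent horizontal directions, so it equals $\mathbb G$. By their Theorem 1.2, every Lipschitz function is then Pansu differentiable almost everywhere for this measure. By their Theorem 1.1, this implies absolute continuity.

**Proposition 4.** *Let $\mu$ be an ergodic $u$-Gibbs measure. If $\mu$ is not special, it is absolutely continuous. If $\mu$ is special, then $h_2(\mu)=h_0(\mu)$.*

*Proof.* In local coordinates, unstable curves are $C^2$ graphs $y=f(x)$. They have slope $f'$ in the plane. Their lifts $(x,f,f')$ to $J^1$ are horizontal in the Heisenberg group, with slope $f''$.

Suppose $k\in\{0,1\}$ and $j^{k+1}$ is not almost surely a function of $j^k$. Then in some chart there are two bounded open intervals with disjoint closures such that, for a positive-measure set of $k$-jets, $f^{(k+1)}$ lies in each interval with positive conditional probability. Restrict $\hat\mu$ to these two events and project to $J^k$.

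Since $\mu$ is $u$-Gibbs, the resulting measures $\nu_1,\nu_2$ satisfy the hypothesis of the theorem. Moreover $0\ne\nu_1\wedge\nu_2\le\mu^k$. So $\mu^k$ has a nonzero absolutely continuous part.

If $\mu$ is not special, apply this with $k=0$. The absolutely continuous part of $\mu$ is invariant, so it equals $\mu$ by ergodicity.

If $\mu$ is special, then $\mu^1$ is carried by a measurable graph over $M$, which has zero volume in $J^1$. The case $k=1$ shows that $j^2$ is a function of $j^1$, hence of $z_0$. ∎

**Lemma 5.** *Let $G_n\to F$ be nondegenerate maps, including the limit. Let $\nu_n\to\mu$ be ergodic $u$-Gibbs measures of these maps, with $\chi^c(\mu)\ge0$. Then $\nu_n$ is absolutely continuous for large $n$.*

*Proof.* If $\chi^c(\nu_n)\ge0$, apply Proposition 4. Along a subsequence with $\chi^c(\nu_n)<0$ we have $\chi^c(\mu)=0$, and Lemma 3 gives
$$\lim h_0(\nu_n)=\chi^u(\mu)=h_0(\mu)>h_1(\mu)\ge\limsup h_1(\nu_n).$$
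So these measures are eventually not special either. ∎

## 4. A Sobolev estimate along typical orbits

In this section $\mu$ is a non-special ergodic $u$-Gibbs measure of $F$ with $\chi^c\ge0$. The transfer operator of a map $G$ is
$$P_Gu(x)=\sum_{Gy=x}\frac{u(y)}{|\det DG(y)|}.$$
For a set $\mathcal N$ of probabilities, put
$$Q_N(\mathcal N)=\sup_{x,\ |\xi|=1}\ \sum_{F^Ny=x,\ e_N(y)\in\mathcal N}\frac1{|\det A_y|\,|A_y^T\xi|^2},\qquad A_y=DF^N(y).$$
Without the restriction on $e_N(y)$, this is the quantity used in [T2].

**Lemma 6.** *For some open neighbourhood $\mathcal N$ of $\mu$, the sequence $Q_N(\mathcal N)$ decays exponentially.*

*Proof.* Given $\varepsilon>0$, take $\mathcal N$ so small that, for every $y$ in the sum, $S_N\phi^u$ and $S_N\phi^c$ are within $\varepsilon N$ of $N\chi^u$ and $N\chi^c$, and
$$\prod_{j<N}g_0(F^jy)\ge e^{-(h_0+\varepsilon)N}.$$
These products have sum at most $1$. By Lemma 3(1) there are therefore at most $e^{(\chi^u+\chi^c+\varepsilon)N}$ terms. Hence
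$$\sum_y|\det A_y|^{-1}\le e^{3\varepsilon N},\qquad|A_y^T\xi|\ge C^{-1}e^{(\chi^c-\varepsilon)N}.\tag{3}$$
This proves the lemma if $\chi^c>0$.

Suppose $\chi^c=0$. Then $h_1<h_0=\chi^u$. Fix $a>0$ and $g_1$ with $-\int\log g_1\,d\mu^1<\chi^u-3a$. Let $w_y$ be a unit vector with $A_yw_y\perp\xi$. Then
$$|A_y^T\xi|=|\det A_y|/|A_yw_y|.$$
We split the sum using a small number $\kappa\in(0,\chi^u)$.

*Terms with $\angle(w_y,E^c)\ge e^{-\kappa N}$.* The $F_1$-orbit of $(y,w_y)$ lies in $\mathcal C$ after $C\kappa N+C$ steps. The only invariant probability on the cone bundle that projects to $\mu$ is $\mu^1$. So if $N\to\infty$ and $e_N(y)\to\mu$, every limit of the empirical measures of these $F_1$-orbits is at least $(1-C\kappa)\mu^1$. Choosing $\kappa$ small, then $\mathcal N$ small and $N$ large, we obtain
$$\prod_{j<N}g_1(F_1^j(y,w_y))\ge e^{-(\chi^u-2a)N}.$$
All these orbits end at the same jet $(x,\xi^\perp)$. So there are at most $e^{(\chi^u-2a)N}$ of them, and they contribute at most $Ce^{(4\varepsilon-2a)N}$.

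*The other terms.* Here $|A_yw_y|\le C(e^{S_N\phi^c}+e^{-\kappa N}e^{S_N\phi^u})$, so $|A_y^T\xi|\ge C^{-1}e^{(\kappa-\varepsilon)N}$. By (3) they contribute at most $Ce^{(5\varepsilon-2\kappa)N}$.

Take $\varepsilon$ small compared with $a$ and $\kappa$. ∎

Fix an open neighbourhood $\mathcal N'$ of $\mu$ with closure in $\mathcal N$. For each $N$ choose a smooth $\psi_0:M\to[0,1]$, supported in $\{e_N\in\mathcal N\}$ and equal to $1$ on $\{e_N\in\mathcal N'\}$. Put $\psi_1=1-\psi_0$. Empirical measures are always taken with respect to $F$.

**Proposition 7.** *There are $c_0,\Lambda>0$ with the following property. For every large $N$, every $G$ in a $C^2$ neighbourhood of $F$ depending on $N$, and every $C^1$ function $f:M\to[0,1]$,*
$$\|P_G^N(f\psi_0u)\|_{H^1}\le e^{-c_0N}\|u\|_{H^1}+C\|u\|_{L^1},$$
$$\|P_G^N(f\psi_1u)\|_{H^1}\le e^{\Lambda N}\|u\|_{H^1}+C\|u\|_{L^1}.$$
*The constant $C$ depends on $N$ and $\|f\|_{C^1}$, but not on $G$.*

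*Proof.* Let $v=P_G^N(f\psi_0u)$. Take smooth functions $\pi_\alpha$ with $\sum\pi_\alpha^2=1$, supported in very small discs $D_\alpha$. Write $\pi_\alpha v=\sum_\beta v_\beta$, with one term for each inverse branch $\beta$ of $G^N$ on $D_\alpha$.

Each branch is close to an $F^N$-preimage $y$ of the centre of $D_\alpha$. Put $A_\beta=A_y$ and $J_\beta=|\det A_\beta|$. If the discs are small and $G$ is close to $F$, then $D\beta\cdot A_\beta$ is close to the identity, and only branches with $e_N(y)\in\mathcal N$ contribute.

By Cauchy–Schwarz, the Fourier transforms satisfy
$$|\xi|^2\Big|\sum_\beta\hat v_\beta(\xi)\Big|^2\le Q_N(\mathcal N)\sum_\beta J_\beta|A_\beta^T\xi|^2|\hat v_\beta(\xi)|^2.$$
The chain rule and a change of variables give
$$J_\beta\|A_\beta^T\nabla v_\beta\|_2^2\le4\int_{\beta(D_\alpha)}(\pi_\alpha^2\circ G^N)|\nabla u|^2+C\int_{\beta(D_\alpha)}|u|^2.$$
Use Plancherel's theorem and sum over $\alpha$ and $\beta$. This yields
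$$\|v\|_{H^1}^2\le8Q_N(\mathcal N)\|\nabla u\|_2^2+C\|u\|_2^2.$$
Now apply Lemma 6 and the inequality $\|u\|_2\le t\|u\|_{H^1}+C_t\|u\|_{L^1}$ with $t$ small.

The second estimate has the same proof, since the unrestricted sum grows at most exponentially. ∎

The next lemma extracts a uniformly regular part of an invariant density.

**Lemma 8.** *There is $C$ with the following property. If $\nu=\rho\,\mathrm{Leb}$ is a $G$-invariant probability and $(G,\nu)$ is close to $(F,\mu)$, then there is a function $v$ with*
$$0\le v\le\rho,\qquad\int v\ge\tfrac12,\qquad\|v\|_{H^1}\le C.$$

*Proof.* Choose $\eta>0$ with $\Lambda\eta-c_0(1-\eta)\le-c_0/2$. Fix a large $N$ with $e^{-c_0N/2}\le1/4$ and $\mu(\psi_1)<\eta/2$; the latter is possible by Birkhoff's theorem. Then also $\nu(\psi_1)<\eta/2$.

Put $T_iu=P_G^N(\psi_iu)$ and $T_w=T_{w_1}\cdots T_{w_k}$ for $w\in\{0,1\}^k$. Let $Z_k$ be the sum of $T_w$ over the words satisfying $w_1+\dots+w_j\le\eta j$ for every $j\le k$.

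The functions $Z_k\rho$ decrease to a function $v\le\rho$. The numbers $\int T_w\rho$ define a stationary process with mean $\nu(\psi_1)<\eta/2$. The maximal ergodic inequality therefore gives $\int v\ge1/2$.

For each word occurring in $Z_k$, Proposition 7 gives
$$\|T_wu\|_{H^1}\le4^{-k}\|u\|_{H^1}+C\sum_{j=1}^k4^{1-j}\|T_{w_{j+1}}\cdots T_{w_k}u\|_{L^1}.$$
There are at most $2^j$ prefixes of length $j$. The last norms have sum at most $\|u\|_{L^1}$ over all suffixes. Hence
$$\|Z_ku\|_{H^1}\le2^{-k}\|u\|_{H^1}+4C\|u\|_{L^1}.$$
Approximate $\rho$ in $L^1$ by smooth functions. Since $Z_k$ contracts $L^1$, the function $v$ is an $L^1$-limit of functions with $H^1$-norm at most $5C$. ∎

We will use traces on curves. For $0\le v\in H^1$, let $v^*$ be the pointwise upper limit of its mollifications at scales $2^{-l}$. Restriction $H^{3/4}(M)\to L^2(\gamma)$ is bounded uniformly over admissible curves. The mollifications converge geometrically in $H^{3/4}$, so $v^*$ represents the trace of $v$ on every such curve. Since $H^1\subset H^{3/4}$ is compact,
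$$v_n\rightharpoonup v\text{ in }H^1,\quad\gamma_n\to\gamma\text{ in }C^1\quad\Longrightarrow\quad\int_{\gamma_n}v_n^*\to\int_\gamma v^*.\tag{4}$$
In Lemma 8 we have $\{v^*>0\}\subset\operatorname{supp}\nu$.

## 5. Finiteness and basins

**Lemma 9.** *Let $G_n\to F$ be nondegenerate maps, including the limit. Let $\nu_n,\nu_n'$ be ergodic $u$-Gibbs measures of $G_n$. Suppose that $\nu_n$ converges to an ergodic measure $\mu$, and that every point of $\operatorname{supp}\hat\mu$ is a limit of points of $\operatorname{supp}\hat\nu_n'$. Then $\nu_n=\nu_n'$ for large $n$.*

*Proof.* Suppose, after passing to a subsequence, that the two measures always differ.

*Case $\chi^c(\mu)<0$.* By (F3), for some $a>0$ the masses $\nu_n(\Lambda_a)$ are bounded below, where $\Lambda_a$ is defined using $G_n$. So we can choose density points $z_n$ of $\Lambda_a\cap B(\nu_n)$ on unstable curves which converge, along a subsequence, to a point $z\in\operatorname{supp}\mu$.

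By the hypothesis and (F2), there are unstable curves $\gamma_n'$, with centres tending to $z$, almost all of whose points lie in $B(\nu_n')$. For large $n$, stable holonomy carries a positive-length subset of $B(\nu_n)$ near $z_n$ to a positive-length subset of $\gamma_n'$. Thus the two basins meet, a contradiction.

*Case $\chi^c(\mu)\ge0$.* Lemmas 5 and 8 give functions $v_n$ below the densities of $\nu_n$. Along a subsequence they converge weakly in $H^1$ to a function $v\ge0$ with $v\,\mathrm{Leb}\le\mu$ and $\int v\ge1/2$. By (F2), some $\hat z\in\operatorname{supp}\hat\mu$ has $\int_{\gamma(\hat z)}v^*>0$.

By (4) and the hypothesis, for large $n$ the integral of $v_n^*$ is positive on a set of unstable curves of positive $\hat\nu_n'$-measure. So $\nu_n'\{v_n^*>0\}>0$.

If $\nu_n'$ is absolutely continuous, this contradicts the mutual singularity of $\nu_n$ and $\nu_n'$.

Otherwise $\chi^c(\nu_n')<0$, by Proposition 4. The forward invariant set $\operatorname{supp}\nu_n$ has positive, hence full, $\nu_n'$-measure. By Lemma 2, $\operatorname{supp}\hat\nu_n'\subset\operatorname{supp}\hat\nu_n$. Apply the first case to the fixed map $G_n$, with constant sequences and the roles of the two measures exchanged. It gives $\nu_n'=\nu_n$, again a contradiction. ∎

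*Proof of Theorem A, except for mixing.* Absolute continuity is Proposition 4.

Suppose there were infinitely many distinct ergodic $u$-Gibbs measures $\nu_n'$. We may assume that they converge to some $\mu'$. Choose an ergodic $u$-Gibbs component $\mu$ of $\mu'$ with $\operatorname{supp}\hat\mu\subset\operatorname{supp}\hat\mu'$. Lemma 9, with $G_n=F$ and $\nu_n=\mu$, gives a contradiction.

Let $\mu_1,\dots,\mu_q$ be the ergodic $u$-Gibbs measures. Lemmas 2 and 9 also give
$$\operatorname{supp}\mu_j\not\subset\operatorname{supp}\mu_i\qquad(j\ne i).\tag{5}$$

We claim that for each $i$ there is $\hat z_i\in\operatorname{supp}\hat\mu_i$ such that every admissible curve $C^1$-close to $\gamma(\hat z_i)$ meets $B(\mu_i)$ in length at least $c>0$. If $\chi^c(\mu_i)<0$, this follows from (F2) and (F3).

Otherwise take $v$ from Lemma 8 and choose $\hat z_i$ with $\int_{\gamma(\hat z_i)}v^*>0$. By (4) and the uniform $L^2$ bound on traces, nearby curves meet $\operatorname{supp}\mu_i$ in length at least $c$. By Lemma 1 and (5), almost every point of that intersection is in $B(\mu_i)$. This proves the claim. By Fubini's theorem, each $\mu_i$ is physical.

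Now let $\gamma$ be admissible and put $B=\bigcup_iB(\mu_i)$. For almost every $z\in\gamma$, some limit of $e_n(z)$ has a component $\mu_i$. The forward orbit of any past of $z$ then accumulates at $\hat z_i$. Along those times, the arcs of $F^n\gamma$ centred at $F^nz$ converge to $\gamma(\hat z_i)$.

Pulling back with bounded distortion shows that $z$ is not a density point of $\gamma\setminus B$. So $\gamma\setminus B$ has zero length. Every compact $C^2$ arc tangent to $\mathcal C$ has an iterate which is a union of admissible curves, so the same holds for it. In particular $B$ has full area, and there are no other physical measures. ∎

## 6. Quasi-compactness

Let $F$ be nondegenerate and let $\mu$ be one of its physical measures. Fix a smooth $\zeta:M\to[0,1]$ such that
$$\zeta=1\text{ near }\operatorname{supp}\mu,\qquad\mu\text{ is the only $u$-Gibbs measure carried by }\operatorname{supp}\zeta.\tag{6}$$
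This is possible by (5). Put $\zeta_N=\prod_{j<N}\zeta\circ G^j$ and
$$L_Gu=\begin{cases}P_G^N(\zeta_Nu)&\text{if }\chi^c(\mu)\ge0,\\ \zeta_N\cdot u\circ G^N&\text{if }\chi^c(\mu)<0.\end{cases}$$

**Proposition 10.** *For every large $N$ there are $\theta>0$, a Banach space $(\mathcal B,\|\cdot\|)$ in which $C^1$ embeds continuously, and a weaker norm $|\cdot|$ in which its unit ball is precompact, such that for $G,G'$ near $F$,*
$$|L_G^nu|\le C|u|,\qquad\|L_Gu\|\le\tfrac12\|u\|+C|u|,\qquad|(L_G-L_{G'})u|\le C\,d_{C^1}(G,G')^\theta\|u\|.\tag{7}$$
*Let $\nu\in\mathcal G(G)$, with $\zeta=1$ on $\operatorname{supp}\nu$.*

* *If $\chi^c(\mu)\ge0$, then $|\cdot|$ is the $L^1$ norm, and $\|\varphi\rho\|\le C\|\varphi\|_{C^1}$ whenever $\nu=\rho\,\mathrm{Leb}$.*
* *If $\chi^c(\mu)<0$, then $|\nu(\varphi u)|\le C\|\varphi\|_{C^1}|u|$.*

By Hennion's theorem [H], the compactness and the first two inequalities in (7) imply
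$$L_G^n=\sum_\omega\omega^n\Pi_\omega+O(e^{-cn})\quad\text{on }\mathcal B.\tag{8}$$
Here the sum is over finitely many eigenvalues of modulus one, and the projections have finite rank.

Both cases of the proof use the following consequence of Lemma 1.

**(LD)** Let $\mathcal N'$ be an open neighbourhood of $\mu$. Call an arc *bad* if its $G^N$-image has length at most $1$, it meets $\operatorname{supp}\zeta_N$, and it contains a point with $e_N\notin\mathcal N'$. There is $c_1>0$ such that, for large $N$ and for $G$ close to $F$ depending on $N$, the union of the bad arcs in any standard pair has measure at most $e^{-c_1N}$.

Indeed, at all points of a bad arc, $e_N$ is $o(1)$-close to the compact set of probabilities that are carried by $\operatorname{supp}\zeta$ and lie outside $\mathcal N'$. By (6), that set is disjoint from $\mathcal G(F)$.

### 6.1. Proof when $\chi^c(\mu)\ge0$

Define a Banach space $\mathcal X\subset L^1$ by the norm
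$$\|u\|_{\mathcal X}=\inf\{t:\ |u|\,\mathrm{Leb}\le t\nu\text{ for some }\nu\in\mathcal A\}.$$
This norm dominates the $L^1$ norm. The operator $P_G^N$ contracts it, since $G^N_*\mathcal A\subset\mathcal A$.

Cover $M$ by finitely many squares foliated by parallel admissible segments. Bound $|u|$ on each segment by its maximum, and use the one-dimensional Sobolev inequality. This gives
$$\|u\|_{\mathcal X}\le C\|u\|_{L^2}^{1/2}\|u\|_{H^1}^{1/2}.$$
So $H^1\subset\mathcal X$ compactly.

Let $\mathcal B$ be the real interpolation space with norm
$$\|u\|=\sup_{t>0}t^{-\theta}K(t,u),\qquad K(t,u)=\inf_{u=u_0+u_1}\big(\|u_0\|_{\mathcal X}+t\|u_1\|_{H^1}\big).$$
For each $t$, its unit ball lies within $\mathcal X$-distance $2t^\theta$ of a bounded subset of $H^1$. Hence $\mathcal B\subset\mathcal X$ compactly. In particular, for every $\varepsilon>0$,
$$\|u\|_{\mathcal X}\le\varepsilon\|u\|+C_\varepsilon\|u\|_{L^1}.\tag{9}$$

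Suppose an operator $T$ satisfies $\|Tu\|_{\mathcal X}\le a\|u\|_{\mathcal X}$ and $\|Tu\|_{H^1}\le b\|u\|_{H^1}+C\|u\|_{L^1}$. Since $\|u_1\|_{L^1}\le\|u\|_{L^1}+\|u_0\|_{\mathcal X}$, for $t\le a/C$ we have
$$K(t,Tu)\le2aK(tb/a,u)+Ct\|u\|_{L^1}.$$
For larger $t$ use $K(t,Tu)\le a\|u\|_{\mathcal X}$. Together these give
$$\|Tu\|\le2a^{1-\theta}b^\theta\|u\|+C'\|u\|_{\mathcal X}.$$

Write $L_G=T_0+T_1$, where now $T_iu=P_G^N(\zeta_N\psi_iu)$. By Proposition 7 we may take $(a,b)=(1,e^{-c_0N})$ for $T_0$.

For a standard pair $\nu$, the measure $\zeta_N\psi_1\nu$ is dominated by the restriction of $\nu$ to its bad $N$-pieces. By (LD), its $G^N$-image is dominated by $e^{-c_1N}$ times an element of $\mathcal A$. This passes to all $\nu\in\mathcal A$ by convexity and compactness. So for $T_1$ we may take $(a,b)=(e^{-c_1N},e^{\Lambda N})$. Thus
$$\|L_Gu\|\le2\big(e^{-c_0\theta N}+e^{(\Lambda\theta-c_1(1-\theta))N}\big)\|u\|+C\|u\|_{\mathcal X}.$$
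Fix $\theta>0$ with $\Lambda\theta<c_1(1-\theta)$. Taking $N$ large and using (9) proves the second inequality in (7). The first holds because $L_G$ contracts $L^1$.

Put $\tau=d_{C^1}(G,G')$. Comparing inverse branches gives $\|(L_G-L_{G'})u\|_{L^1}\le C\tau\|u\|_{H^1}$. The left side is also at most $2\|u\|_{\mathcal X}$. So it is at most $CK(\tau,u)\le C\tau^\theta\|u\|$, which is the third inequality.

Finally, $L_G\rho=\rho$. The Cesàro averages of the powers of $L_G$ contract $L^1$. By (8), on the dense subspace $\mathcal B\subset L^1$ they converge to a projection of finite rank. Hence $\rho$ lies in the range of that projection, and (7) gives $\|\rho\|\le2C$. Multiplication by a $C^1$ function is bounded on $\mathcal X$ and on $H^1$, hence on $\mathcal B$. ∎

### 6.2. Proof when $\chi^c(\mu)<0$

Here we use norms of the type introduced by Demers and Liverani [DL].

Fix a finite smooth partition of unity with small supports. Near each support take orthonormal coordinates $(x,y)$ in which the cones avoid the $y$-direction. Choose short intervals $I'\Subset I$ so that each support lies over $I'$.

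A *graph* is a curve $\gamma(x)=(x,f(x))$, $x\in I$, in one of these charts, tangent to $\mathcal C$, with $\operatorname{Lip}f'$ bounded by a fixed large constant. A *weight* is a Lipschitz function $g$ on $I$ vanishing outside $I'$. Put $\langle u;\gamma,g\rangle=\int g\cdot u\circ\gamma\,dx$. Reading $C^1$ as Lipschitz for weights, define
$$|u|_\kappa=\sup_{\gamma,\ \|g\|_{C^\kappa}\le1}|\langle u;\gamma,g\rangle|\qquad(\kappa=\tfrac12,1),$$
$$[u]=\sup_{\gamma\ne\tilde\gamma,\ \|g\|_{C^1}\le1}\frac{|\langle u;\gamma,g\rangle-\langle u;\tilde\gamma,g\rangle|}{\|\gamma-\tilde\gamma\|_\infty^\theta}.$$
In the second formula the two graphs lie in the same chart, and $\theta<1/4$ will be chosen below.

Let $\mathcal B$ be the completion of $C^1$ for $\|u\|=|u|_{1/2}+[u]$, and put $|u|=|u|_1$. The pairs $(\gamma,g)$ with $\|g\|_{C^1}\le1$ form a precompact set in the uniform topology. The unit ball of $\mathcal B$ is equicontinuous on this set. The Arzelà–Ascoli theorem gives the required compactness.

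Cutting $G^N\gamma$ with the partition of unity gives
$$\langle L_Gu;\gamma,g\rangle=\sum_i\langle u;\gamma_i,g_i\rangle.$$
For large $N$, the margin $I\setminus I'$ ensures that all the $\gamma_i$ are full graphs. Their preimages are arcs $A_i\subset\gamma$ with bounded overlap. Let $w_i$ be the length of $A_i$. Bounded distortion and backward contraction give
$$\|g_i\|_{C^\kappa}\le Cw_i\big(\|g\|_\infty+e^{-\kappa\sigma N}\|g\|_{C^\kappa}\big).\tag{10}$$
The constant is independent of $N$, because $\zeta_N$, read on $\gamma_i$, is uniformly Lipschitz. Applying (10) at the times $nN$ gives $|L_G^nu|\le C|u|$.

Let $\|g\|_{C^{1/2}}\le1$. Subtract from $g$ its piecewise linear interpolant on a mesh of $I'$ of size about $e^{-\sigma N}$, and apply (10) to both parts. We obtain
$$|L_Gu|_{1/2}\le Ce^{-\sigma N/2}|u|_{1/2}+C_N|u|.\tag{11}$$

Next let $\tau=\|\gamma-\tilde\gamma\|_\infty\le\tau_0$, where $\tau_0$ is small depending on $N$. The pieces of the two images can be matched, allowing zero weights. Put $\lambda_i=\max_{A_i}e^{S_N\phi^c}$.

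A displacement of size $\tau$ produces, to first order, a displacement normal to $\gamma_i$ of size at most $C\tau|\det DG^N|/|DG^N\gamma'|$. Therefore $\|\gamma_i-\tilde\gamma_i\|_\infty\le C\lambda_i\tau$.

Interpolation gives $\|\gamma'-\tilde\gamma'\|_\infty\le C\tau^{1/2}$. So if $\|g\|_{C^1}\le1$, then $\|g_i-\tilde g_i\|_\infty\le C_N\tau^{1/2}$, and hence $\|g_i-\tilde g_i\|_{C^{1/2}}\le C_N\tau^{1/4}$. The quotient defining $[L_Gu]$ is thus at most
$$C\sum_{g_i\ne0}w_i\lambda_i^\theta\,[u]+C_N\tau_0^{1/4-\theta}|u|_{1/2}.$$

The estimate (LD) applies to graphs too, since they split into standard pairs after boundedly many iterates. It gives
$$\sum_{g_i\ne0}w_i\lambda_i^\theta\le C\big(e^{\theta\chi^c(\mu)N/2}+e^{(C\theta-c_1)N}\big).$$
Choose $\theta$ small, then $N$ large, then $\tau_0$ small. For $\tau>\tau_0$ the quotient is at most $C\tau_0^{-\theta}|u|$. Together with (11), this proves the second inequality in (7).

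For the third inequality, match the pieces of $G^N\gamma$ and $G'^N\gamma$ in the same way. The curves and the weights differ uniformly by at most $C_Nd_{C^1}(G,G')$. The weights therefore differ in $C^{1/2}$ by at most $C_Nd_{C^1}(G,G')^{1/2}$, and the inequality follows.

Finally, write $\nu=G^n_*\nu$ and represent $\nu$ as an average of standard pairs. Cut their images with the partition of unity. Apart from end pieces, whose total mass tends to zero, this expresses $\nu$ by graphs and weights of bounded total Lipschitz norm. Hence $|\nu(\varphi u)|\le C\|\varphi\|_{C^1}|u|$. ∎

## 7. Mixing and stability

For $\nu$ as in Proposition 10, in the two respective cases,
$$\int\varphi\cdot\psi\circ G^{Nn}\,d\nu=\int\psi\,L_G^n(\varphi\rho)\,d\mathrm{Leb}\qquad\text{or}\qquad\nu(\varphi\,L_G^n\psi).\tag{12}$$

*End of the proof of Theorem A.* Apply (8) and (12) to $F$, $\mu$ and the functions $\psi\circ F^j$, $0\le j<N$. The correlation at time $n$ is then a trigonometric sum in $n$, with frequencies in a fixed finite set, plus an error $O(e^{-cn}\|\varphi\|_{C^1}\|\psi\|_{C^1})$.

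By the mean ergodic theorem, this trigonometric sum is the correlation of the projections of $\varphi$ and $\psi$ to the closed span of the eigenfunctions in $L^2(\mu)$. Since $C^1$ is dense in $L^2(\mu)$, there are only finitely many eigenvalues. By ergodicity they are simple and form a group, which is therefore the group of $p$-th roots of unity for some $p$. The corresponding cyclic decomposition of $\mu$ gives (1). ∎

*Proof of Theorem C.* Put $F=F_{s_0}$. Below, $G$ ranges over the maps $F_s$, and $G\to F$ means $s\to s_0$.

**Step 1: continuation of the measures.** Let $\mu_1,\dots,\mu_q$ be the physical measures of $F$. They are linearly independent, so there are continuous functions $f_i$ with $\mu_j(f_i)=\delta_{ij}$. Let $\mu_i(G)$ be an ergodic measure maximizing the integral of $f_i$ over $\mathcal G(G)$. Continuity of $\mathcal G$ at $s_0$ implies $\mu_i(G)\to\mu_i$.

Let $G_n\to F$, and let $\nu_n'$ be ergodic $u$-Gibbs measures of $G_n$. A subsequence converges to a measure with some component $\mu_i$. By Lemma 9, eventually $\nu_n'=\mu_i(G_n)$ along it. So for $G$ near $F$, the measures $\mu_i(G)$ are all the physical measures of $G$.

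**Step 2: a common cutoff.** The supports may jump. Let $K_i$ be the compact set of all limits of points of $\operatorname{supp}\mu_i(G_n)$, over all sequences $G_n\to F$.

Suppose $K_i$ met $B(\mu_j)$ for some $j\ne i$. By Lemma 2, a Hausdorff limit of the sets $\operatorname{supp}\hat\mu_i(G_n)$ would contain $\operatorname{supp}\hat\mu_j$. Lemma 9 would then give $\mu_i(G_n)=\mu_j(G_n)$, which is false.

So $K_i$ carries no $u$-Gibbs measure other than $\mu=\mu_i$. Choose $\zeta$ satisfying (6) and equal to $1$ near $K_i$. Then $\zeta=1$ on $\operatorname{supp}\mu_i(G)$ for all $G$ near $F$. If $\chi^c(\mu)\ge0$, these measures have densities $\rho_G$, by Lemma 5.

Apply Proposition 10 with $N$ coprime to the period of $\mu$, so that $\mu$ is ergodic for $F^N$.

**Step 3: the peripheral spectrum of $L_F$.** Let $|\omega|=1$. In the first case, an eigenvector for $\omega$ defines a complex measure $\vartheta$ such that
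$$F^N_*(\zeta_N\vartheta)=\omega\vartheta,\qquad|\vartheta|\le C\nu\text{ for some }\nu\in\mathcal A.$$
In the second case the same holds for eigenvectors of the dual operator. Indeed, they are linear combinations of the functionals
$$\langle\Pi_\omega u;\gamma,g\rangle=\lim_{n\to\infty}\frac1n\sum_{k<n}\omega^{-k}\langle L_F^ku;\gamma,g\rangle,$$
and each of these is such a measure.

Comparing total masses shows that $\zeta_N=1$ almost everywhere for $|\vartheta|$, and that $|\vartheta|$ is $F^N$-invariant. The invariant measure $\sum_{j<N}F^j_*|\vartheta|$ is therefore carried by $\operatorname{supp}\zeta$. By Theorem A it is also carried by the union of the basins. So it is a multiple of $\mu$, and $\vartheta\ll\mu$.

By ergodicity of $F^N$, the eigenvalue $1$ is simple. If $\mu$ is mixing, then $F^{Nn}_*\vartheta$ converges, so there is no other eigenvalue of modulus one.

**Step 4: perturbation.** We use the Keller–Liverani theorem [KL] in the following form. Suppose a family of operators satisfies (7), with any constant less than $1$ in place of $\frac12$, and the compactness assumption. Suppose one of them has $1$ as a simple eigenvalue and the rest of its spectrum in a smaller disc. Then all nearby operators have a simple eigenvalue near $1$, and their powers on the complementary invariant subspace decay at a uniform exponential rate.

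This applies to $R_G=(I+L_G)/2$. The eigenvalue near $1$ is exactly $1$, because $\mu_i(G)$ supplies a fixed vector or a fixed functional. Thus $R_G^n=\Pi_G+O(e^{-cn})$ uniformly, where $\Pi_G$ has rank one.

Put $\tau=d_{C^1}(G,G')$. Telescoping $R_G^n-R_{G'}^n$ gives
$$|(\Pi_G-\Pi_{G'})u|\le C(n\tau^\theta+e^{-cn})\|u\|.$$
With $n$ proportional to $|\log\tau|$, the right side is at most $C\tau^{\theta/2}\|u\|$.

In the first case take $u=\rho_G$. Then $\|\rho_G-t\rho_{G'}\|_{L^1}\le C\tau^{\theta/2}$ for some scalar $t$, and integration gives $|t-1|\le C\tau^{\theta/2}$.

In the second case apply the functional $\mu_i(G)$. This gives
$$|\mu_i(G)(\varphi)-t\,\mu_i(G')(\varphi)|\le C\tau^{\theta/2}\|\varphi\|_{C^1},$$
with $t$ independent of $\varphi$. Taking $\varphi=1$ bounds $|t-1|$. This proves the Hölder estimates.

If $\mu$ is mixing, the perturbation theorem applies to $L_G$ itself. Then (12) gives uniform exponential mixing. ∎

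## 8. Proof of Theorem B

Define
$$\mathcal T=\{F\in\mathcal{PH}^2:\ h_2(\mu)<\chi^u(\mu)\text{ for every ergodic }\mu\in\mathcal G(F)\text{ with }\chi^c(\mu)\ge0\}.$$
A special ergodic $u$-Gibbs measure with $\chi^c\ge0$ has $h_2=h_0\ge\chi^u$, by Proposition 4 and Lemma 3. So all maps in $\mathcal T$ are nondegenerate.

### Openness

Suppose $G_n\to F\in\mathcal T$, and $G_n$ has an ergodic $u$-Gibbs measure with $\chi^c\ge0$ and $h_2\ge\chi^u$. By Theorem A, a limit of these measures is a finite combination $\sum a_i\mu_i$ of ergodic $u$-Gibbs measures, with $a_i>0$. By Lemma 3,
$$\sum a_i\chi^c(\mu_i)\ge0,\qquad\sum a_i(h_2-\chi^u)(\mu_i)\ge0.$$
If $\chi^c(\mu_i)<0$, the corresponding term of the second sum is nonpositive, by Lemma 3(1). If $\chi^c(\mu_i)\ge0$, it is negative. The first inequality shows that the latter case occurs, a contradiction.

So $\mathcal T$ is open. By compactness of $[0,1]^d$, the families contained in $\mathcal T$ form an open set.

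### Density

We use parameter exclusion for many inverse branches at once, as in [T1], but applied to 2-jets.

Suppose density fails. Then there is a nonempty open set $\mathcal V$ of $C^\infty$ families, each of which leaves $\mathcal T$. Shrink $\mathcal V$ so that it is bounded in $C^3$ and the constants in (2) are uniform. We may also assume that $\phi^u\le A$, and that all unstable directions make an angle at least $3\theta_0$ with $E^c$. Fix
$$\varepsilon=\sigma/100,\qquad\text{an integer }k>2(d+4)(A+1)/\sigma.$$
For a past, write $U_j=S_j\phi^u(z_{-j})$ and $V_j=S_j\phi^c(z_{-j})$.

**Step 1: variation of jets.** Let $G$ be a member of a family in $\mathcal V$. A *marked $n$-past* of $x$ is an orbit $z_{-n},\dots,z_0=x$ together with an oriented direction at $z_{-n}$ making an angle at least $\theta_0$ with $E^c$. Let $\Phi$ be the pair (tangent angle, curvature) at $x$ of the $G^n$-image of the straight line in this direction. The curvatures of all intermediate images are uniformly bounded.

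A jet with unit tangent $v$ and curvature $\varkappa$ is sent by $G$ to a jet with curvature
$$\frac{\varkappa\det DG+\det(DGv,D^2G(v,v))}{|DGv|^3}.$$
So the derivative of one step in the variables (angle, curvature) is lower triangular. Its diagonal entries are $\det DG/|DGv|^2$ and $\det DG/|DGv|^3$, and its remaining entry is bounded.

Let $D_j$ be the product of these derivatives over the last $j$ steps. Its diagonal entries have sizes $e^{V_j-U_j}$ and $e^{V_j-2U_j}$. Its off-diagonal entry is at most $Ce^{V_j-U_j}\sum_ie^{-U_i}$. Hence
$$\|D_j\|\le Ce^{V_j-U_j}\le Ce^{-\sigma j}.\tag{13}$$

Now vary $x$ by $\delta x$ and $G$ by a vector field $Y$. Continue the past and keep the marked direction fixed. By (2),
$$|\delta z_{-j}|\le C(|\delta x|+\|Y\|_{C^0})\sum_{i\le j}e^{V_i-V_j}.$$
This displacement changes $\Phi$ by at most $C\|D_{j-1}\||\delta z_{-j}|$. These effects are summable over $j$, because $e^{V_i-U_j}\le Ce^{-\sigma j}$ for $i\le j$. Therefore, uniformly in $n$,
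$$\delta\Phi=\sum_{j=1}^nD_{j-1}B_jY+O(|\delta x|+\|Y\|_{C^0}),\tag{14}$$
where, evaluating at $z_{-j}$,
$$B_jY=\Big(\frac{\det(DGv,DYv)}{|DGv|^2},\ \frac{\det(DGv,D^2Y(v,v))}{|DGv|^3}+O(|DY|)\Big).$$
In particular, $\Phi$ is uniformly Lipschitz in $x$ and in the parameter $s$.

**Step 2: independent perturbations.** For each $m$ we will choose $m'>m$, depending only on $m$, $k$ and $\mathcal V$. Call $k$ pasts of the same point *$(m,\eta)$-separated* if
$$\operatorname{dist}(z^i_{-m},z^{i'}_{-j})\ge\eta\qquad\text{for }1\le j\le m',\ (i',j)\ne(i,m).$$

Let $\ell<\eta/10$. For each point of an $\ell$-net, take a rescaled bump function equal to $1$ within distance $2\ell$ and supported within distance $3\ell$. Let $E$ be the finite-dimensional space spanned by these bumps times polynomial vector fields of degree at most two.

Consider $k$ separated marked pasts. For the $i$-th one, put $z_*=z^i_{-m}$. Let $v$ be its tangent direction there, and let $e$ be a unit normal to $DGv$. Using a bump $\pi$ centred within distance $\ell$ of $z_*$, take the two fields
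$$\pi(z)\langle v,z-z_*\rangle\,e,\qquad\ell^{-1}\pi(z)\langle v,z-z_*\rangle^2e.$$
Multiply all curvature coordinates by $\ell$; this preserves the bound (13). By (14), the derivative of $(\Phi_1,\dots,\Phi_k)$ along these $2k$ fields has the form
$$\mathbf D+O(e^{-\sigma m'})+O(\ell).$$
Here $\mathbf D$ collects the terms with $j=m$. By separation it is block diagonal, and the other terms with $j\le m'$ vanish. The blocks are triangular, and $\|\mathbf D^{-1}\|\le C_m$ independently of $\ell$ and $m'$.

Choose $m'$ large and then $\ell$ small, so that the error has norm less than $1/(4C_m)$. With the same fields and the same matrix $\mathbf D$, the error remains less than $1/(2C_m)$ under small changes of the map, of the points up to depth $m'$, and of the jets up to depth $m$.

**Step 3: a map outside $\mathcal T$ has many coincidences.** Given numbers $a,b$, call a past *$(n,\varepsilon)$-regular* if
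$$|U_j-ja|\le\varepsilon n,\qquad|V_j-jb|\le\varepsilon n\qquad(0\le j\le n).$$

Suppose $F_s\notin\mathcal T$, as witnessed by $\mu$. Choose rationals $a$ and $b\ge0$ within $\varepsilon/2$ of $\chi^u$ and $\chi^c$, with $a\le A+1$. Then $a-b\ge\sigma/2$.

Condition $\hat\mu$ on a typical 2-jet. By Lemma 3(2), almost every past is $(n,\varepsilon)$-regular for all large $n$, and its first $n$ steps then have conditional probability at most $e^{-(a-\varepsilon)n}$. In particular the conditional measure has no atoms.

Since $\mu$ is ergodic and has no atoms, the base point is not periodic. Its preimages at different depths are therefore distinct. So for suitable $m$ and rational $\eta>0$, a tuple of $k$ independent pasts is $(m,\eta)$-separated with probability at least $1/2$.

Consequently, for some $n_0$ the family has the following property:

> **(∗)** For every $n\ge n_0$ there are a parameter $s$, a 2-jet, and at least $e^{k(a-2\varepsilon)n}$ separated $k$-tuples of $(n,\varepsilon)$-regular pasts having this 2-jet, whose truncations to length $n$ are distinct tuples.

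For fixed $(a,b,m,\eta,n_0)$, property (∗) is closed. This follows from compactness, the continuity of unstable jets, and the uniform separation of distinct preimages of a point.

There are countably many choices of these data. By Baire's theorem, one choice works for all families in a nonempty open subset of $\mathcal V$. Fix a family $(F_s)$ in that subset. Then $(F_s+t)_s$ satisfies (∗) for all small $t\in E$.

**Step 4: counting.** Let $n$ be large, and put
$$\tau=e^{-6\varepsilon n},\qquad\Delta=e^{(b-2a+6\varepsilon)n}\ll\tau.$$
Constants in this step do not depend on $n$. Let $t$ range over a cube $Q\subset E$ of side $\tau$ centred at $0$. Divide $M\times[0,1]^d$ into cubes $R$ of side comparable to $\tau$. Over each $R\times Q$, the $n$-pasts of $x$ under $F_s+t$ form smooth branches. Retain the branches that are $(n,\varepsilon)$-regular somewhere.

A retained branch is $(n,2\varepsilon)$-regular throughout $R\times Q$. To see this, follow a segment starting at a point where it is $(n,\varepsilon)$-regular. As long as it is $(n,2\varepsilon)$-regular, we have $e^{V_i-V_j}\le e^{4\varepsilon n}$ for $i\le j$, because $b\ge0$. So all its points move by at most $Cne^{4\varepsilon n}\tau=o(1)$. The sums $U_j,V_j$ then change by $o(n)$, and the claim follows by continuity.

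For fixed $(s,t)$, different branches send the $x$-square to disjoint sets. For retained branches these sets have area at least $c\tau^2e^{-(a+b+4\varepsilon)n}$. So at most $Ce^{(a+b+16\varepsilon)n}$ branches are retained.

Mark each retained branch with the directions of an $e^{-an}$-net that stay at angle at least $\theta_0$ from $E^c(z_{-n})$ over $R\times Q$. The number of marked branches over each $R\times Q$ is at most
$$Ce^{(2a+b+16\varepsilon)n}.\tag{15}$$

Consider an infinite regular past. Its direction at depth $n$ is within $e^{-an}$ of a mark, and its curvature there is bounded. By (13) and the size of the second diagonal entry of $D_n$, its angle and curvature at depth $0$ differ from the corresponding $\Phi$ by at most
$$C\big(e^{-an}e^{V_n-U_n}+e^{V_n-2U_n}\big)\le C\Delta.$$

Take a $\Delta$-net in each $R$, and a $\Delta$-net of values $w$ in the bounded set of possible angles and curvatures. In total there are $O(\Delta^{-d-4})$ triples $(x,s,w)$. By (∗) and the Lipschitz bound of Step 1, every $t\in Q$ satisfies at least $e^{k(a-2\varepsilon)n}$ conditions of the form
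$$|\Phi_i(x,s,t)-w|\le C\Delta\qquad(1\le i\le k).\tag{16}$$
Each condition is indexed by a triple $(x,s,w)$ and by a $k$-tuple of marked branches which is separated somewhere in $R\times Q$.

Fix one such condition. Over $R\times Q$, the points up to depth $m'$ and the jets up to depth $m$ vary by $O(\tau)$, by Step 1. So Step 2 provides a $2k$-dimensional subspace of $E$ such that $t\mapsto(\Phi_1,\dots,\Phi_k)$ is uniformly bi-Lipschitz on each slice of $Q$ parallel to it. By Fubini's theorem, (16) holds on a proportion at most $C(\Delta/\tau)^{2k}$ of $Q$.

Averaging over $t\in Q$ and using (15), we get
$$e^{k(a-2\varepsilon)n}\le C\Delta^{-d-4}\Big(e^{(2a+b+16\varepsilon)n}(\Delta/\tau)^2\Big)^k=C\Delta^{-d-4}e^{k(3b-2a+40\varepsilon)n}.$$
Letting $n\to\infty$ gives
$$k\big(3(a-b)-42\varepsilon\big)\le2(d+4)a\le2(d+4)(A+1).$$
The left side is at least $k\sigma$. This contradicts the choice of $k$, and proves Theorem B. ∎
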